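\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\let\eps\varepsilon
\def\PP{\mathcal{P}}
\def\Opt{\textsc{Opt}}
\def\etal{\textsl{et~al.}}

\begin{document}

\title{On the Union of Fat Objects, with Applications to\\ Covering and Domination}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\PP$ be a family of $n$ locally fat objects in the plane, each bounded by a constant number of convex arcs, where arcs of different objects meet at most $s$ times. We prove that the union of $\PP$ has $O(\lambda_{s+2}(n))$ vertices, just like the upper envelope of $n$ such arcs. In particular, the maximum complexity of the union of $n$ fat triangles is $\Theta(n\alpha(n))$. This closes the gap between the lower bound of Matou\v{s}ek \etal\ (1994) and the $O(n\log^* n)$ bound of Aronov \etal\ (2014). The same method gives $\eps$-nets of size $O(\frac1\eps\alpha(\frac1\eps))$ with respect to fat triangles.

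For fat triangles, these results yield approximation factors of $O(\log\alpha(n))$ for weighted set cover and $O(\alpha(n))$ for hitting set and dominating set.
\end{abstract}

\section{Introduction}

By an \emph{object} we mean a closed planar region bounded by a Jordan curve that consists of at most $b$ \emph{convex arcs}, that is, connected pieces of boundaries of convex sets. An arc may be straight, and it may bulge into the object or out of it. Convex bodies, simple polygons with at most $b$ sides, and Jordan regions of constant description complexity are all of this kind. Following de Berg~\cite{dB08}, we call an object $o$ \emph{locally $\gamma$-fat} if the following holds for every disk $D$ that is centered in $o$ and does not contain $o$: the component of $D\cap o$ containing the center has area at least $\gamma\cdot\mathrm{area}(D)$. A triangle is \emph{$\delta$-fat} if all its angles are at least $\delta$.

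A \emph{vertex} of the union of a family of objects is a point of the boundary of the union that lies on the boundaries of two objects. We make the usual general position assumption that no point lies on three boundaries. We write $\lambda_s(n)$ for the maximum length of a Davenport--Schinzel sequence of order $s$ on $n$ symbols, and $\alpha(n)$ for the inverse Ackermann function. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $\PP$ be a family of $n$ locally $\gamma$-fat objects in general position, in which two arcs of different objects have at most $s\ge1$ common points. Then the union of $\PP$ has
\[
O\bigl(\gamma^{-3}\lambda_{s+2}(n)\bigr)
\]
vertices, where the implied constant depends only on $b$ and $s$. In particular, for fixed $\delta>0$, the union of $n$ $\delta$-fat triangles has $O(n\alpha(n))$ vertices.
\end{theorem}

Pseudo-disks and fat objects are the two classical families with small unions. For pseudo-disks, a tight linear bound goes back to Kedem \etal~\cite{KLPS}. For fat triangles, Matou\v{s}ek \etal~\cite{MPSSW} proved an upper bound of $O(n\log\log n)$ and noted a lower bound of $\Omega(n\alpha(n))$. The upper bound was later reduced to $O(n2^{\alpha(n)}\log^*n)$~\cite{EAS} and then to $O(n\log^*n)$~\cite{ABES}. For curved objects, a series of papers~\cite{ES,Ef,dB08,dB10} led to the bound $\gamma^{-4}n2^{O(\log^*n)}$ of Aronov, de Berg, Ezra, and Sharir~\cite{ABES}. To the best of our knowledge, the bounds of~\cite{ABES} were the best available.

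The dependence on $n$ in Theorem~\ref{thm:main} is tight, because an envelope is a special case of a union. Take $n$ segments whose upper envelope has $\Omega(n\alpha(n))$ breakpoints~\cite{WS}, compress them until they are almost horizontal, and hang an equilateral triangle from each. The envelope survives on the boundary of the union. For larger $s$, start from $n$ smooth graphs with at most $s$ pairwise intersections and $\Omega(\lambda_{s+2}(n))$ breakpoints on their envelope~\cite{SA}. Make them concave by subtracting a common multiple of $x^2$, compress them, and hang an almost square region from each.

The key step of our proof is a way to list the vertices of a union. We use the classical Z-order of a quadtree~\cite{Mo}, in coordinates so skewed that a whole quadrant fits inside an object. In this order the boundary of the union, with all its holes, behaves like a single envelope. Two supporting ideas are taken from~\cite{dB08,dB10,ABES}: cutting a fat boundary into nearly straight arcs with a triangular region beneath each, and counting crossings by a density argument. We prove the versions of these that we need.

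The same order also applies to points. Combined with the interval chains of Alon \etal~\cite{AKNSS}, it improves the $O(\frac1\eps\log\log\frac1\eps)$ bound of Aronov, Ezra, and Sharir~\cite{AES} on $\eps$-nets for fat triangles.

\begin{theorem}\label{thm:net}
Fix $\delta>0$. Given a probability measure $\mu$ on a finite planar point set $P$, and $0<\eps\le1$, one can compute in polynomial time a subset of $P$ of size $O(\frac1\eps\alpha(\frac1\eps))$ that meets every $\delta$-fat triangle $T$ with $\mu(T)\ge\eps$.
\end{theorem}

Aronov, Donakonda, Ezra, and Pinchasi~\cite{ADEP} showed that the intersection hypergraph of $n$ pseudo-disks has $O(nk^3)$ edges of cardinality at most $k$. They deduced a constant-factor approximation for dominating set. Such a bound fails for fat triangles, already for $k=2$. Indeed, place $n$ tiny triangles on an almost flat concave arc; the equilateral triangle hanging from the chord between any two of them meets only these two. In Section~\ref{sec:app} we get around this obstacle by combining their theorem with Theorems~\ref{thm:main} and~\ref{thm:net}. The outcome is an $O(\alpha(n))$-approximation for dominating set in intersection graphs of fat triangles. We also obtain improved factors for weighted set cover and for hitting set.

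\section{Proof of Theorem~\ref{thm:main}}

\subsection{Preliminaries}

\paragraph*{Fat triangles.}
A convex object of area $A$ and diameter $d$ is locally $A/(\pi d^2)$-fat. To see this, shrink it by the factor $r/d$ toward the center of a given disk of radius $r<d$. Every altitude of a $\delta$-fat triangle of diameter $d$ is at least $\delta d/2$, so such a triangle is locally $\Omega(\delta)$-fat. For triangles, $b=3$ and $s=1$.

\paragraph*{Davenport--Schinzel sequences.}
A sequence has \emph{order} $s$ if adjacent symbols are distinct and no two symbols form an alternating subsequence of length $s+2$. It is known that $\lambda_3(n)=\Theta(n\alpha(n))$~\cite{HS}, and that $\lambda_{s+2}(n)\le n2^{O(\alpha(n)^{\lfloor s/2\rfloor})}$ for $s\ge2$~\cite{Pe}. For a constant $C$ we have $\lambda_s(Cn)=O(\lambda_s(n))$: if we keep $n$ of the $Cn$ symbols at random, then each adjacent pair survives with constant probability.

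\paragraph*{Frames and the Z-order.}
A \emph{frame} is a system of linear coordinates $(X,Y)$, not necessarily orthogonal. The following notions refer to a given frame. A point $p$ \emph{dominates} a point $q\ne p$ if $X(p)\ge X(q)$ and $Y(p)\ge Y(q)$. We write $\|p\|=\max(|X(p)|,|Y(p)|)$. A \emph{dyadic square} of side $h$, where $h$ is an integer power of two, is a set $[ih,(i+1)h)\times[jh,(j+1)h)$ with $i,j\in\mathbb Z$.

Order the four children of every dyadic square, and also the four half-open quadrants of the plane, as follows: upper left, lower left, upper right, lower right. Two distinct points lie either in different quadrants, or in different children of the smallest dyadic square containing both. We order the points as these quadrants or children are ordered. The resulting linear order $\prec$ is the \emph{Z-order}. It has two immediate properties.
\begin{enumerate}[(Z1)]
\item Every dyadic square is an interval of $\prec$.
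\item If $p\ne q$, $X(p)\le X(q)$, and $Y(p)\ge Y(q)$, then $p\prec q$.
\end{enumerate}

The proof has three steps. We first cut the boundaries into arcs that have a simple form in one of a few frames (Lemma~\ref{lem:standard}). Next we show that the arcs of one frame appear on the union, in the Z-order, as a sequence of order $s+2$ (Lemma~\ref{lem:ds}). Finally, we show that the portions of arcs defined by this sequence have low density (Lemma~\ref{lem:density}), which allows us to count their crossings.

\subsection{The Analysis}

Put $L=\gamma/80$; we may assume that $\gamma\le1$. Each frame in this section arises from a Cartesian coordinate system $(x,y)$ through
\begin{equation}\label{eq:frame}
X=3x-y/L,\quad Y=y/L-2x,\qquad\text{that is,}\qquad x=X+Y,\quad y=L(2X+3Y).
\end{equation}

\begin{lemma}\label{lem:standard}
There is a set of $O(1/\gamma)$ frames of the form~\eqref{eq:frame} with the following property. The boundary of any locally $\gamma$-fat object $o$ can be cut into \emph{standard arcs}, each contained in a convex arc of $o$ and assigned to a frame, with $O(1)$ arcs per frame. In its frame, a standard arc $e$ lies in a dyadic square $Q(e)$, of side $h(e)$, and satisfies:
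\begin{enumerate}[{\rm(A1)}]
\item $e$ is the graph of a function of $X$, and all its chords have slopes in $[-1,-\frac12]$;
\item if $p\in e$ dominates $q$ and $\|p-q\|\le3h(e)$, then $q$ lies in the interior of $o$.
\end{enumerate}
\end{lemma}

We derive this from the next lemma, which is the only place where fatness is used.

\begin{lemma}\label{lem:shadow}
There is a set of $O(1/\gamma)$ Cartesian coordinate systems with the following property. The boundary of any locally $\gamma$-fat object $o$ can be cut into subarcs of its convex arcs, each assigned to a system, with $O(1)$ subarcs per system. In its system, each subarc is the graph of an $L$-Lipschitz function $g$ on an interval $[u,v]$, and the interior of $o$ contains the region
\begin{equation}\label{eq:shadow}
\bigl\{(x,y)\ \big|\ u<x<v,\ \ 0<g(x)-y<5L\min(x-u,v-x)\bigr\}.
\end{equation}
\end{lemma}

\begin{proof}
Orient $\partial o$ so that $o$ lies to its right. Divide the circle of directions into $O(1/\gamma)$ intervals of length at most $L$. Along a convex arc, the tangent direction turns monotonically, by at most $2\pi$. Hence we can cut $\partial o$ into arcs, $O(b)$ for each interval, so that all forward chords of an arc have directions in its interval. Fix such an arc $a$, and let the positive $x$-axis point to the middle of its interval. Then $a$ is the graph of an $L$-Lipschitz function $g$, and $o$ lies immediately below it.

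In these coordinates, split $\partial o$ into $O(b)$ auxiliary pieces. Each is a vertical segment, or a graph whose chord slopes are all at least $10L$, or all at most $-10L$, or all in $[-10L,10L]$. Cut $a$ by the vertical lines through the endpoints of these pieces. Let $[u,v]$ be the $x$-range of one of the $O(b)$ resulting subarcs, and put $\ell=v-u$.

Within the open slab $u<x<v$, the boundary of $o$ consists of disjoint graphs that span the slab, one of which is $g$. Let $g_0$ be the next graph below $g$, and put $w=g-g_0>0$. The open region between the two graphs lies in the interior of $o$. It therefore suffices to show that $w(x)\ge5L\min(x-u,v-x)$.

If the slopes of $g_0$ are at least $10L$, then $w$ decreases at a rate of at least $9L$, so $w(x)\ge9L(v-x)$. If they are at most $-10L$, then symmetrically $w(x)\ge9L(x-u)$.

Otherwise, $w$ is $11L$-Lipschitz. Let $D$ be the disk of radius $\ell/3$ centered at the point of $a$ with abscissa $(u+v)/2$. It lies in the open slab, so it does not contain $o$. The points just above $g$ and just below $g_0$ are outside $o$. Hence the component of $D\cap o$ containing the center lies between the two graphs. By fatness, $\frac{2\ell}{3}\sup w\ge\gamma\pi\ell^2/9$, so $\sup w>\gamma\ell/2=40L\ell$. Thus $w\ge29L\ell$ throughout the slab.
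\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:standard}]
Take a subarc from Lemma~\ref{lem:shadow}, put $\ell=v-u$, and split the subarc at $x=(u+v)/2$. We treat the right half, in the frame~\eqref{eq:frame}. The left half is treated in the same way after reversing the $x$-axis, which doubles the number of frames.

A chord with $\Delta x>0$ has $\Delta y=tL\Delta x$ for some $|t|\le1$. Then $\Delta X=(3-t)\Delta x$ and $\Delta Y=-(2-t)\Delta x$. This proves (A1), and shows that the $X$-extent of the right half is at most $2\ell$. Let $h$ be the power of two in $(\ell/48,\ell/24]$. The right half meets $O(1)$ dyadic squares of side $h$, each in a connected piece. These pieces are the standard arcs.

For (A2), let $p$ lie on the right half and dominate $q$, with $\|p-q\|\le3h$. Put $d=x(p)-x(q)$. By~\eqref{eq:frame},
\[
0<d\le6h\le\ell/4\qquad\text{and}\qquad 2Ld\le y(p)-y(q)\le3Ld .
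\]
Since $p$ lies on the right half, both $x(q)-u$ and $v-x(q)$ are at least $d$. Since $g$ is $L$-Lipschitz, $Ld\le g(x(q))-y(q)\le4Ld$. Hence $q$ lies in the region~\eqref{eq:shadow}.
\end{proof}

Apply Lemma~\ref{lem:standard} to all the objects of $\PP$, and discard the $O(n/\gamma)$ vertices of the union that are endpoints of standard arcs. Each remaining vertex lies on exactly two standard arcs. Color the standard arcs red and blue so that at least half of these vertices lie on arcs of different colors; a random coloring achieves this in expectation. Let $V$ be the set of these bichromatic vertices. It suffices to bound $|V|$.

A \emph{class} consists of all standard arcs with a given frame and a given color. There are $O(1/\gamma)$ classes, each with $O(n)$ arcs, and a point of $V$ lies on at most one arc of each class. For each class, list the points of $V$ that lie on its arcs in the Z-order of its frame, and label each point by its arc. A \emph{run} is a maximal group of consecutive points with the same label.

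\begin{lemma}\label{lem:ds}
Every class has $O(\lambda_{s+2}(n))$ runs.
\end{lemma}

\begin{proof}
We show that the labels of the runs form a sequence of order $s+2$. Suppose, to the contrary, that listed points $p_1\prec\dots\prec p_m$, with $m=s+4$, lie alternately on two arcs $e$ and $f$. Name the arcs so that $h(f)\le h(e)$. Some point $p_0$ of $e$ lies between two points of $f$ in the Z-order. By (Z1), $p_0\in Q(f)$.

We claim that if $p\in e$, $q\in f$, and one of these points dominates the other, then $\|p-q\|\le3h(f)$. Suppose that $p$ dominates $q$; the other case follows by reversing all signs. By (A1), one coordinate of $p-p_0$ is nonpositive. This coordinate is at least $-h(f)$, because $p-q$ has nonnegative coordinates and $\|q-p_0\|\le h(f)$. By (A1) again, $\|p-p_0\|\le2h(f)$, and the claim follows.

By the claim and (A2), a point of either arc that is dominated by a point of the other arc lies in the interior of an object. The points $p_i$ lie on the boundary of the union, so
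\begin{equation}\label{eq:undominated}
\text{no $p_i$ is dominated by a point of the other arc.}
\end{equation}
In particular, neither of $p_i,p_{i+1}$ dominates the other. Then (Z2) gives $X(p_1)<\dots<X(p_m)$.

Both arcs are therefore graphs over the whole interval $[X(p_2),X(p_{m-1})]$. For $1<i<m$, consider the point of the other arc with the same $X$-coordinate as $p_i$. It is not $p_i$, which lies on only one arc of the class. By~\eqref{eq:undominated}, it is not above $p_i$. Hence it is strictly below $p_i$. The difference of the two functions thus alternates in sign at $m-2$ places, so $e$ and $f$ have at least $m-3=s+1$ common interior points. This is impossible, whether the arcs belong to one object or to two.
\end{proof}

The \emph{span} of a run is the portion of its arc between its first and last points. By (A1) and (Z2), an arc is traversed from left to right in increasing Z-order. Hence a span contains all the points of its run, and lies in the $\prec$-interval between its two ends. For different runs of one class, these intervals are disjoint.

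\begin{lemma}\label{lem:density}
A Euclidean disk of radius $r>0$ meets $O(1/\gamma)$ spans of Euclidean diameter at least $r$ from any one class.
\end{lemma}

\begin{proof}
Let $h$ be the power of two in $(r/4,r/2]$. By (A1) and~\eqref{eq:frame}, the Euclidean length of a chord of a span is at most its $X$-extent. So a span as in the statement has $X$-extent at least $2h$. It therefore contains a point $z$ whose $X$-coordinate differs by at least $h$ from those of both ends, and by at most $h$ from that of a point of the span inside the disk.

The dyadic square of side $h$ containing $z$ contains neither end of the span. By (Z1), the whole square lies in the $\prec$-interval of the span. Different spans thus receive disjoint squares. By~\eqref{eq:frame}, each of these squares has Euclidean area $Lh^2$ and lies within Euclidean distance $O(r)$ of the center of the disk. There is room for only $O(1/L)$ of them.
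\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:ds}, there are $O(\gamma^{-1}\lambda_{s+2}(n))$ spans in all. Each point of $V$ lies on two spans that belong to different objects. Charge it to the one of smaller Euclidean diameter, breaking ties arbitrarily.

A span that is a single point is charged at most once. A span of diameter $r>0$ lies in a disk of radius $r$. By Lemma~\ref{lem:density}, applied to every class, it meets $O(\gamma^{-2})$ spans of diameter at least $r$. It shares at most $s$ points with each of them that belongs to another object. Hence $|V|=O(\gamma^{-3}\lambda_{s+2}(n))$.
\end{proof}

For triangles, the dependence on fatness can be moved into an additive term, the same one as in~\cite{ABES}. Let $M(\PP)$ denote the number of edges on the boundary of the union of $\PP$, and let $H(\PP)$ denote the number of components of its complement. Pach and Tardos~\cite{PT} proved that $H(\PP)=O(\frac{|\PP|}{\delta}\log\frac2\delta)$ for $\delta$-fat triangles. The combination lemma of Edelsbrunner \etal~\cite{EGS}, in the form used in~\cite{MPSSW}, states that any two families of triangles satisfy
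\[
M(\PP_1\cup\PP_2)\le M(\PP_1)+M(\PP_2)+O\bigl(|\PP_1|+|\PP_2|+H(\PP_1\cup\PP_2)\bigr).
\]

\begin{corollary}
The union of $n$ $\delta$-fat triangles has $O\bigl(n\alpha(n)+\frac n\delta\log^2\frac2\delta\bigr)$ vertices, with an absolute implied constant.
\end{corollary}

\begin{proof}
Translate and scale a copy of each triangle so that it has diameter $1$ and a vertex at the origin. Group the triangles by the cells of a grid of width $c\delta$ that contain the other two vertices of the copy. There are $O(\delta^{-4})$ groups. The linear map that turns one copy in a group into a unit equilateral triangle has norm $O(1/\delta)$. For a small absolute constant $c$, it therefore makes all members of the group $\frac\pi4$-fat. By Theorem~\ref{thm:main}, the unions of the groups have total complexity $O(n\alpha(n))$. Now merge the groups in pairs, in $O(\log\frac2\delta)$ rounds. By the two results just quoted, each round adds $O(\frac n\delta\log\frac2\delta)$ to the total.
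\end{proof}

\section{Proof of Theorem~\ref{thm:net}}\label{sec:net}

\subsection{Preliminaries}

From now on, implied constants may depend on $\delta$.

\paragraph*{Canonical frames and slices.}
Fix $O(1)$ \emph{canonical directions} such that consecutive ones differ by at most $\delta/3$. Each pair of consecutive directions defines a \emph{canonical frame}, in which they are the directions of $(-1,0)$ and $(0,-1)$. Every angle of a $\delta$-fat triangle contains such a pair in its interior.

In a given frame, put $f_t=tX+(1-t)Y$ for $0<t<1$. A \emph{lower halfplane} is a set of the form $\{f_t\le c\}$. A \emph{slice} is the intersection of a lower halfplane with an interval of the Z-order.

\paragraph*{Interval chains.}
A \emph{$k$-chain} in $\{1,\dots,m\}$ is a sequence of $k$ nonempty intervals of integers, each starting immediately after the previous one ends. A triple $i<j<l$ \emph{stabs} the chain if its members lie in three different intervals of the chain. Let $\alpha_j$ be the $j$th function of the inverse Ackermann hierarchy, so that $\alpha_j(m)\le3$ for $j\ge\alpha(m)$.

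\begin{theorem}[Alon \etal~\cite{AKNSS}]\label{thm:chains}
For $k\ge6$, all $k$-chains in $\{1,\dots,m\}$ are stabbed by a family of $O(m\,\alpha_{\lfloor k/2\rfloor}(m))$ triples, with an absolute implied constant. In particular, $O(m)$ triples suffice if also $k\ge2\alpha(m)$.
\end{theorem}

The family is given by an explicit recursion, which takes polynomial time.

\subsection{The Analysis}

We need two facts about slices.

\begin{lemma}\label{lem:slices}
Every $\delta$-fat triangle is the union of $O(1)$ slices in canonical frames.
\end{lemma}

\begin{lemma}\label{lem:bridge}
Let $A$ and $B$ be nonempty finite sets such that every point of $A$ precedes every point of $B$ in the Z-order. Then there are $p^*\in A$ and $q^*\in B$ such that every lower halfplane that meets both $A$ and $B$ contains $p^*$ or $q^*$.
\end{lemma}

Both follow from one monotonicity property.

\begin{lemma}\label{lem:mono}
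Let $p\prec q$. Within $(0,1)$, the set of $t$ with $f_t(p)\le f_t(q)$ is closed upward, and the set of $t$ with $f_t(q)\le f_t(p)$ is closed downward.
\end{lemma}

\begin{proof}
Write $q-p=(\Delta X,\Delta Y)$. The sign of $f_t(q)-f_t(p)$ is that of $\Delta X+\frac{1-t}{t}\Delta Y$. If $\Delta Y\le0$, this expression is nondecreasing in $t$. If $\Delta Y>0$, then $\Delta X>0$ by (Z2), and the expression is always positive.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:slices}]
Let $v$ be a vertex of the triangle $T$, and let $W\supset T$ be the wedge bounded by the two sides at $v$. Choose a canonical frame whose two directions point from $v$ into the interior of $W$. Then $W=H_1\cap H_2$, where $H_i=\{f_{t_i}\le f_{t_i}(v)\}$ and $0<t_1<t_2<1$. By Lemma~\ref{lem:mono}, a point $p\prec v$ of $H_1$ also lies in $H_2$, and a point $p\succ v$ of $H_2$ also lies in $H_1$. Thus
\[
W=\bigl(H_1\cap\{p\mid p\preceq v\}\bigr)\cup\bigl(H_2\cap\{p\mid p\succeq v\}\bigr).
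\]
By (Z1), the intersection of $W$ with any dyadic square is a union of two slices.

Let $T_v$ consist of the points of $T$ whose barycentric coordinate at $v$ is at least $\frac13$. Their distance from the line of the opposite side is at least $\delta\cdot\mathrm{diam}(T)/6$. Hence $T_v$ is covered by $O(1)$ dyadic squares $Q$ that meet $T_v$ and avoid this line. For each of them, $Q\cap T=Q\cap W$. The three sets $T_v$ cover $T$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:bridge}]
For $p\in A$, let $U_p$ be the set of $t$ with $f_t(p)\le\min_B f_t$. For $q\in B$, let $D_q$ be the set of $t$ with $f_t(q)\le\min_A f_t$. By Lemma~\ref{lem:mono}, the sets $U_p$ are closed upward, so they are nested; let $U_{p^*}$ be the largest. The sets $D_q$ are likewise nested; let $D_{q^*}$ be the largest. Considering a minimizer of $f_t$ on $A\cup B$, we see that $U_{p^*}\cup D_{q^*}=(0,1)$.

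Suppose that $\{f_t\le c\}$ meets both $A$ and $B$. If $t\in U_{p^*}$, then $f_t(p^*)\le\min_B f_t\le c$. If $t\in D_{q^*}$, then $f_t(q^*)\le\min_A f_t\le c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:net}]
By Lemma~\ref{lem:slices}, a $\delta$-fat triangle of measure at least $\eps$ contains a slice of measure at least $\eps'=\Omega(\eps)$. So it suffices to fix a canonical frame and to hit all its slices of measure at least $\eps'$.

Let $k\ge6$ be an integer, and put $\eta=\eps'/(2k+4)$. Put in the net the at most $1/\eta$ points of measure at least $\eta$. Sort the other points in the Z-order, and divide them greedily into consecutive blocks $P_1,\dots,P_m$, each of measure less than $2\eta$, with $m\le1/\eta+1$. Since $m=O(k/\eps)$, we can choose $k=O(\alpha(1/\eps))$ so that $k\ge2\alpha(m)$.

Take the $O(m)$ triples of Theorem~\ref{thm:chains}. For each triple $i<j<l$, apply Lemma~\ref{lem:bridge} to
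\[
A=P_{i+1}\cup\dots\cup P_j\qquad\text{and}\qquad B=P_{j+1}\cup\dots\cup P_l,
\]
and put $p^*$ and $q^*$ in the net. The net has $O(k/\eps)$ points, as required. All steps take polynomial time; if $1/\eps>|P|$, we simply return $P$.

Consider a slice $H\cap I$ of measure at least $\eps'$, where $H$ is a lower halfplane and $I$ is an interval. If it contains a point of measure at least $\eta$, we are done. Otherwise it meets at least $k+2$ blocks, and all of them except the first and the last are contained in $I$. So there are indices $a_1<\dots<a_k$ of blocks that lie in $I$ and meet $H$. The $k$-chain
\[
[a_1,a_2-1],\ [a_2,a_3-1],\ \dots,\ [a_{k-1},a_k-1],\ \{a_k\}
\]
is stabbed by one of our triples $i<j<l$. The interval of the chain that contains $j$ starts in $(i,j]$, and the one that contains $l$ starts in $(j,l]$. Hence the sets $A$ and $B$ of this triple both meet $H$. They lie in $I$, because $a_1\le i<l\le a_k$. By Lemma~\ref{lem:bridge}, $H\cap I$ contains a point of the net.
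\end{proof}

\section{An application to the set cover and dominating set problems}\label{sec:app}

\paragraph*{Problem statement.}
In the \textsc{weighted set cover} problem, the input consists of points and of objects with nonnegative weights, and we seek a lightest subfamily that covers all the points. In the \textsc{hitting set} problem, we seek a smallest subset of the given points that meets all the objects. In the \textsc{dominating set} problem there are only objects, and we seek a smallest subfamily that intersects every object. We write $n$ for the total number of points and objects, and $\Opt$ for the optimal value.

\paragraph*{Related work.}
Set cover is APX-hard for fat triangles~\cite{HP}, and dominating set is APX-hard for fat objects of constant description complexity~\cite{EL}. For weighted set cover by fat triangles, the bound of~\cite{ABES} and the method of Chan \etal~\cite{CGKS} give the factor $O(\log\log^*n)$. For hitting set, the nets of~\cite{AES} give the factor $O(\log\log\Opt)$. Constant factors are known for covering by fat triangles of similar size, and for several other special families; see the overview in~\cite{BCM}. We are not aware of a published sublogarithmic factor for dominating set with arbitrary fat triangles.

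\begin{theorem}\label{thm:app}
For $\delta$-fat triangles, with $\delta$ fixed, the following approximation factors can be achieved in expected polynomial time:
\begin{enumerate}[{\rm(i)}]
\item $O(\log\alpha(n))$ for weighted set cover;
\item $O(\alpha(\Opt))$ for hitting set;
\item $O(\alpha(n))$ for dominating set.
\end{enumerate}
All three factors hold relative to the optimal fractional solution.
\end{theorem}

We use two known results. The \emph{trace} of an element on a family of sets is the subfamily of the sets that contain it.

\begin{theorem}[Chan \etal~\cite{CGKS}]\label{thm:cgks}
Let $\varphi\ge2$ be a nondecreasing function and let $c$ be a constant. Suppose that in a weighted set cover instance of size $n$, the elements have $O(m\varphi(m)k^c)$ distinct traces of cardinality at most $k$ on any $m$ of the sets. Then one can compute, in expected polynomial time, a cover whose weight is $O(\log\varphi(n^{O(1)}))$ times the fractional optimum.
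\end{theorem}

\begin{theorem}[Aronov \etal~\cite{ADEP}; Keszegh~\cite{Ke} for two unrelated families]\label{thm:pd}
Let $\PP$ and $\mathcal F$ be two families of pseudo-disks, with $|\PP|=m$. As $S$ ranges over $\mathcal F$, there are $O(mk^3)$ distinct sets $\{D\in\PP\mid D\cap S\ne\emptyset\}$ of cardinality at most $k$.
\end{theorem}

\paragraph*{Covers and hitting sets.}
To prove (i), enlarge the triangles slightly, so that they are in general position, cover the same input points, and have no input point on their boundaries. Consider any $m$ of them. By Theorem~\ref{thm:main} and the Clarkson--Shor bound~\cite{CS}, the number of boundary crossings that lie in the interiors of at most $k\le m$ triangles is
\[
O\bigl(k^2\lambda_3(\lceil m/k\rceil)\bigr)=O(mk\,\alpha(m)).
\]
With $O(m)$ exceptions, a face of the arrangement that lies in at most $k$ triangles is incident to such a crossing, and a crossing is incident to at most four faces. So there are $O(mk\,\alpha(m))$ traces of cardinality at most $k$, and (i) follows from Theorem~\ref{thm:cgks}. For the objects of Theorem~\ref{thm:main}, with $b$, $\gamma$ and $s\ge2$ fixed, the same count gives the factor $O(\alpha(n)^{\lfloor s/2\rfloor})$.

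To prove (ii), compute an optimal fractional hitting set, of value $\tau\le\Opt$. Divide it by $\tau$, and apply Theorem~\ref{thm:net} with $\eps=1/\tau$.

\paragraph*{Dominating sets.}
From each vertex of each triangle, draw a segment in a canonical direction to the opposite side. We call these segments the \emph{spokes} of the triangle.

\begin{lemma}\label{lem:spokes}
Two $\delta$-fat triangles $S$ and $T$ intersect if and only if at least one of the following holds:
\begin{enumerate}[{\rm(a)}]
\item $T$ contains a vertex of $S$;
\item $S$ contains an endpoint of a spoke of $T$;
\item a spoke of $T$ meets a spoke of $S$ that is not parallel to it.
\end{enumerate}
\end{lemma}

\begin{proof}
Each condition clearly implies that the triangles intersect. For the converse, we first note that a segment that meets a triangle, and has both endpoints outside it, meets one of its spokes. Indeed, the line of the segment passes through a vertex, or separates a vertex from the opposite side. It therefore meets the spoke from that vertex. The meeting point lies in the triangle, and hence on the segment.

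Suppose that $S$ and $T$ intersect, and that (a) and (b) fail. Then $T\not\subseteq S$, so some side of $S$ meets $T$. Both endpoints of this side lie outside $T$, so it meets a spoke $\sigma$ of $T$. Both endpoints of $\sigma$ lie outside $S$, so $\sigma$ meets a spoke $\sigma'$ of $S$. If the two spokes were parallel, then $\sigma$ would contain $\sigma'$, and with it a vertex of $S$. This is impossible, since (a) fails.
\end{proof}

To prove (iii), let $(x_T)$ be an optimal fractional dominating set, of value $\tau$. For each triangle $S$, one of the three conditions of Lemma~\ref{lem:spokes} is satisfied by triangles $T$ of total value at least $\frac13$. Assign $S$ to such a condition. We dominate the three groups separately.

If $S$ is assigned to (a), then one of its vertices is covered to an extent of at least $\frac19$. By (i), all these vertices can be covered by $O(\tau\log\alpha(n))$ triangles.

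For (b), put mass $x_T$ on each of the six endpoints of the spokes of $T$. The total mass is $6\tau$, and each $S$ in this group contains mass at least $\frac13$. Theorem~\ref{thm:net}, with $\eps=1/(18\tau)$, gives $O(\tau\alpha(\tau))$ endpoints that hit all these triangles. For each endpoint we select a triangle that owns it.

If $S$ is assigned to (c), then it has a spoke $\sigma(S)$ that is met by spokes of a single other canonical direction, of total value $\Omega(1)$. Classify the triangles $S$ by this pair of directions. Each of the $O(1)$ pairs gives a set cover instance of fractional value $O(\tau)$. Its elements are segments of one direction, and its sets are segments of another direction. Lengthen all the segments slightly, move collinear ones apart by a much smaller amount, and thicken them into thin rectangles. This preserves the instance, and makes each of the two families pairwise disjoint, hence a family of pseudo-disks. By Theorems~\ref{thm:pd} and~\ref{thm:cgks}, we can find $O(\tau)$ spokes that meet all the spokes $\sigma(S)$. We select the triangles that own them.

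Altogether we have selected a dominating set of $O(\tau\alpha(n))$ triangles. This proves Theorem~\ref{thm:app}.

\section*{Discussion}

Theorem~\ref{thm:main} determines the dependence of the union complexity on $n$, but we do not know the correct dependence on $\gamma$. We also do not know whether the factors in Theorems~\ref{thm:net} and~\ref{thm:app} can be replaced by constants. Unlike the result of~\cite{ADEP} for pseudo-disks, our dominating set algorithm does not handle weights. The only step that fails is the use of Theorem~\ref{thm:net}, since Lemma~\ref{lem:bridge} selects extreme points regardless of their cost. Finally, it would be interesting to know whether a skewed Z-order can sharpen the near-quadratic bounds on the union of fat polyhedra in three dimensions.

\end{document}
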